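\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\def\Ad{\mathop{\rm Ad}\nolimits}
\def\id{\mathop{\rm id}\nolimits}
\def\ev{\mathop{\rm ev}\nolimits}
\def\Hom{\mathop{\rm Hom}\nolimits}
\newcommand{\K}{{\cal K}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title{Equivariant $E$-theory is not compactly generated}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Call a separable $G$-$C^*$-algebra $P$ {\it compact} if $E^G(P,-)$ commutes
with countable direct sums. We prove that the compact objects do not generate
equivariant $E$-theory when $G$ is $SL(n,{\bf Z})$, $n\geq 3$, or
$Sp(2n,{\bf Z})$, $n\geq 2$, or belongs to a much larger class of groups with
Kazhdan subgroups. There is then a type I algebra which is non-zero in $E^G$
but receives no non-zero morphism from a compact object, and ${\bf C}$ cannot
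be built from compact objects. We also construct a norm-continuous family of
asymptotically split extensions of $C^*_r({\bf F}_2)$ along which the
$KK$-class of the middle algebra changes. Thus the Universal Coefficient
Theorem is not stable under small Kadison--Kastler perturbations.
\end{abstract}

\section{Introduction}

The $E$-theory of Connes and Higson, \cite{CH}, differs from $KK$-theory in
which extensions it regards as trivial. Manuilov and Thomsen showed in
\cite{MT1}, and for group actions in \cite{MT2}, that after suspension the
right notion of triviality is asymptotic splitting: the quotient map has
right inverses which are multiplicative and equivariant in the limit. A
condition of this kind can be examined on finitely many elements at a time
and up to a given tolerance. This lies behind the relation between $E$-theory
and shape theory, \cite{B,D}, and behind the topology on the $E$-groups,
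\cite{CS}. Bunke and Duenzinger gave it a categorical form by proving that
the equivariant category $E^G$ of \cite{GHT} is compactly assembled for every
countable group $G$, \cite{BD}.

Their theorem raises the question whether these finite tests can be carried
out by algebras. An algebra $P$ is {\it compact} if $E^G(P,-)$ commutes with
countable direct sums. Examples are the algebras $c_0(G/F)$ with $F$ finite,
for which this functor is $F$-equivariant $K$-theory. The category is
{\it compactly generated} if every non-zero object receives a non-zero
morphism from a compact one. Asking for this is a stable and equivariant
counterpart of Blackadar's question, \cite{B}, whether every separable
$C^*$-algebra is an inductive limit of semiprojective ones. As far as we
know it has not been decided for any group. We show that the answer is
negative in general.

Let $G$ be a countable group with a subgroup $H$ which has property (T) and
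a non-zero class in $H^2(H,{\bf R})$. Assume that $H$ has finite index or
that the class is bounded. This covers $SL(n,{\bf Z})$ for $n\geq 3$, all
countable groups containing $Sp(4,{\bf Z})$, and all countable groups
containing a hyperbolic Kazhdan group with positive second Betti number.
Then the following hold.
\begin{enumerate}
\item[1)] There is a separable type I $G$-algebra $J$ which is non-zero in
$E^G$, while $E^G(P,J)=0$ for every compact $P$.
\item[2)] The algebra ${\bf C}$ cannot be obtained from compact objects by
$E^G$-equivalences, suspensions, extensions, direct sums, direct summands
and inductive limits.
\end{enumerate}
When $H=G$ the algebra $J$ is just the cone over the compact operators, with
an action twisted by a $2$-cocycle that varies along the cone. The main
point is that a compact object tolerates a small twist, and that the amount
it tolerates does not depend on the twist already present. It therefore
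sees no change along the whole family. Property (T), on the other hand,
makes the $K$-theory of the full crossed product jump.

The way in which a real parameter can defeat compact objects is familiar in
algebra from Keller's example, \cite{Ke}. The rigidity of projective
representations of Kazhdan groups which we use is due to Nicoara, Popa and
Sasyk, \cite{NPS}, and was applied to lifting problems in \cite{ISW}. Kazhdan
projections as obstructions in $K$-theory go back to \cite{S,HLS}. For
reduced crossed products, and under the Baum--Connes conjecture with
coefficients, $K$-theory is constant along a path of cocycles, \cite{ELPW}.

We have not been able to treat the trivial group, and Blackadar's question
remains open. Without a group action we can show that continuous deformation
changes the $KK$-class.
\begin{enumerate}
\item[3)] There is a path of asymptotically split extensions of
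$C^*_r({\bf F}_2)$ by the compact operators, continuous in the uniform norm,
whose middle algebras satisfy the UCT up to a certain time and afterwards
are not $KK$-equivalent to any exact $C^*$-algebra.
\end{enumerate}
Completely close $C^*$-algebras have the same $K$-theory, \cite{Kh}, and
close separable nuclear ones are isomorphic, \cite{CSSWW}. Statement 3) bears
on the question in \cite[Section 7]{CSSW} of how $KK$-theory behaves under
perturbation: the $KK$-class is not stable. Close extensions were first used
in perturbation theory in \cite{CC}. Our closeness estimate, which combines
the representations of \cite{PS} with Fell absorption, is the one used in
\cite{OA} to obtain close separable algebras that are not spatially
conjugate.

\section{Compact objects and twisted families}

Throughout, $G$ is a countable discrete group, and a $G$-algebra is a
separable $C^*$-algebra with an action of $G$. We write $SA$ for the
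suspension of $A$, $\lambda$ for the left regular representation, and $\K$
for the compact operators on $l_2(G)$ with the action $\Ad\lambda$.
Isomorphism in $E^G$ is denoted by $\simeq$. We use the following properties
of $E^G$, for which see \cite[Chapters 6 and 7]{GHT}.
\begin{enumerate}
\item[(E1)] Equivariant $*$-homomorphisms define morphisms, and homotopic
ones define the same morphism. Bott periodicity holds.
\item[(E2)] An equivariant extension $0\to J\to B\to A\to 0$ has a
Connes--Higson class $\partial\in E^G(SA,J)$, natural for morphisms of
extensions, and gives six-term exact sequences in both variables. In
particular, $x\in E^G(P,A)$ lifts to $E^G(P,B)$ if and only if
$\partial\circ Sx=0$.
\item[(E3)] The maximal tensor product with a $G$-algebra is a functor on
$E^G$, and it commutes with $*$-homomorphisms applied to the other factor.
The functor $A\mapsto A\otimes\K$ is naturally isomorphic to the identity.
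\item[(E4)] Restriction to a subgroup $H$ is a functor $E^G\to E^H$, and the
full crossed product is a functor $E^H\to E$.
\item[(E5)] A countable direct sum or sequential inductive limit of algebras
which are $\simeq 0$ is $\simeq 0$.
\end{enumerate}

A $G$-algebra $P$ is {\it compact} when the natural map
$$
\bigoplus_n E^G(P,B_n)\longrightarrow E^G\Bigl(P,\bigoplus_n B_n\Bigr)
$$
is bijective for every sequence of $G$-algebras $B_n$. A morphism from $P$
to $\bigoplus_nB_n$ then has only finitely many non-zero components. If $P$
is compact, so are $SP$ and $P\otimes\K$.

\bigskip

Let $Y$ be a compact metrizable $G$-space. By a {\it cocycle} we mean a
continuous function $\omega:G\times G\times Y\to{\bf R}$ which vanishes when
one of the group variables is the identity and satisfies
\begin{equation}\label{coc}
\omega(g,h,ly)+\omega(gh,l,y)=\omega(g,hl,y)+\omega(h,l,y).
\end{equation}
The case where $Y$ is a point already contains all the ideas. For
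$s\in{\bf R}$, $g\in G$ and $y\in Y$ define a unitary on $l_2(G)$ by
$$
\lambda_s(g,y)\delta_h=e^{is\omega(g,h,h^{-1}y)}\delta_{gh}.
$$
It depends $*$-strongly continuously on $(s,y)$, and
$\lambda_0(g,y)=\lambda(g)$. By (\ref{coc}),
\begin{equation}\label{proj}
\lambda_s(g,hy)\lambda_s(h,y)=e^{is\omega(g,h,y)}\lambda_s(gh,y).
\end{equation}
For a bounded interval $I\subseteq{\bf R}$, possibly a single point, let
$D_I$ be the algebra $C_0(I\times Y,\K)$ with the action
$$
(g\cdot f)(s,gy)=\lambda_s(g,y)f(s,y)\lambda_s(g,y)^*.
$$
This is an action because the scalar in (\ref{proj}) disappears under
conjugation. The algebras $D_I$ are of type I, so tensor products with them
are unambiguous. We have $D_{\{0\}}=C(Y)\otimes\K$, and we denote by
$u:\K\to D_{\{0\}}$ the equivariant embedding as constant functions.

\begin{thm}\label{MAIN}
Let $\omega$ be a cocycle.

\medskip

a$)$ If $P$ is compact, then $E^G(P,D_{(a,b]})=0$ and
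$P\otimes D_{(a,b]}\simeq 0$ for all $a<b$.

\medskip

b$)$ Suppose that a subgroup $H\subseteq G$ with property {\rm (T)} fixes an
isolated point $y_0\in Y$, and that $\omega_0(g,h)=\omega(g,h,y_0)$,
$g,h\in H$, is non-zero in $H^2(H,{\bf R})$. Then
$D_{(-b,0]}\not\simeq 0$ for all sufficiently small $b>0$.
\end{thm}

Part a) rests on two lemmas. The first says that a short piece of the family
splits in $E$-theory after tensoring with a compact object.

\begin{lemma}\label{lift}
Let $P$ be compact. There are $\delta>0$ and
$\sigma\in E^G(P\otimes\K,P\otimes D_{[0,\delta]})$ such that
$$
(\id_P\otimes\ev_0)\circ\sigma=\id_P\otimes u,
$$
where $\ev_0:D_{[0,\delta]}\to D_{\{0\}}$ is evaluation at $s=0$.
\end{lemma}

{\bf Proof.} Let ${\cal E}$ be the $C^*$-algebra of all sequences
$(k,f_1,f_2,\ldots)$ with $k\in\K$ and $f_n\in D_{[0,1/n]}$ such that
$f_n(0,y)=k$ for all $n$ and $y$, and
$$
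\lim_{n\to\infty}\ \sup_{s,y}\|f_n(s,y)-k\|=0.
$$
For fixed $g$ and $k$ the function
$(s,y)\mapsto\lambda_s(g,y)k\lambda_s(g,y)^*$ is norm-continuous and equals
$\lambda(g)k\lambda(g)^*$ at $s=0$. As $Y$ is compact, it follows that $G$
acts on ${\cal E}$ coordinatewise. We obtain an equivariant extension
\begin{equation}\label{big}
0\longrightarrow\bigoplus_n D_{(0,1/n]}\longrightarrow{\cal E}
\longrightarrow\K\longrightarrow 0 .
\end{equation}
The $n$-th coordinate maps it to the extension
\begin{equation}\label{small}
0\longrightarrow D_{(0,1/n]}\longrightarrow D_{[0,1/n]}
\longrightarrow D_{\{0\}}\longrightarrow 0,
\end{equation}
and induces $u$ on the quotients. Tensor (\ref{big}) and (\ref{small}) with
$P$, and let $\partial$ and $\partial_n$ be the resulting Connes--Higson
classes. By naturality the $n$-th component of
$$
\partial\in E^G\Bigl(S(P\otimes\K),\ \bigoplus_nP\otimes D_{(0,1/n]}\Bigr)
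$$
is $\partial_n\circ S(\id_P\otimes u)$. Since $S(P\otimes\K)$ is compact,
this component vanishes for some $n$. By (E2), $\id_P\otimes u$ lifts to
$P\otimes D_{[0,1/n]}$.
\hfill $\Box$

\medskip

The second lemma uses that twists add under tensor products. It holds for
intervals in any position, and this is what makes the argument uniform.

\begin{lemma}\label{null}
Let $I=(a,b]$ with $b-a\leq\delta$. The equivariant $*$-homomorphism
$$
m:D_I\otimes D_{[0,\delta]}\to D_I\otimes\K,\qquad
m(f\otimes f')(s,y)=f(s,y)\otimes f'(0,y),
$$
is equivariantly homotopic to $0$.
\end{lemma}

{\bf Proof.} For $r\in{\bf R}$ and $y\in Y$ define a diagonal unitary on
$l_2(G)\otimes l_2(G)$ by
$$
V_r(y)(\delta_h\otimes\delta_k)=
e^{-ir\omega(h,h^{-1}k,k^{-1}y)}\,\delta_h\otimes\delta_k .
$$
It is $*$-strongly continuous in $(r,y)$, and $V_0(y)=1$. We claim that
\begin{equation}\label{fell}
V_r(gy)\bigl(\lambda_s(g,y)\otimes\lambda_r(g,y)\bigr)=
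\bigl(\lambda_{s+r}(g,y)\otimes\lambda(g)\bigr)V_r(y).
\end{equation}
Both sides send $\delta_h\otimes\delta_k$ to a multiple of
$\delta_{gh}\otimes\delta_{gk}$. With $z=k^{-1}y$ the two multiples agree if
$$
\omega(g,k,z)-\omega(gh,h^{-1}k,z)=
\omega(g,h,h^{-1}y)-\omega(h,h^{-1}k,z),
$$
and this is (\ref{coc}) at the point $z$ with $l=h^{-1}k$.

Extend the elements of $D_I$ by zero at $s=a$. For $v\in[0,1]$ and
$s\in[a,b]$ put $r=(1-v)(s-a)$. Then $r\in[0,\delta]$ and $s-r\in[a,b]$. Set
$$
m_v(f\otimes f')(s,y)=
V_r(y)\bigl(f(s-r,y)\otimes f'(r,y)\bigr)V_r(y)^* .
$$
The right-hand side is a norm-continuous function of
$(v,s,y)\in[0,1]\times[a,b]\times Y$ with values in $\K\otimes\K$, and it
vanishes at $s=a$. Hence $(m_v)$ is a homotopy of $*$-homomorphisms into
$D_I\otimes\K$. Each $m_v$ is equivariant, by (\ref{fell}) with $s-r$ in
place of $s$. For $v=1$ we have $r=0$, so $m_1=m$. For $v=0$ we have
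$s-r=a$, so $m_0=0$.
\hfill $\Box$

\medskip

We can now prove a) of Theorem \ref{MAIN}. Let $\delta$ and $\sigma$ be
given by Lemma \ref{lift}, and let first $I=(a,b]$ have length at most
$\delta$. The map $m$ factors as $m=\mu\circ(\id\otimes\ev_0)$, where
$$
\mu:D_I\otimes D_{\{0\}}\to D_I\otimes\K,\qquad
\mu(f\otimes f')(s,y)=f(s,y)\otimes f'(y),
$$
and $\mu\circ(\id\otimes u)$ is the identity of $D_I\otimes\K$. For
$x\in E^G(P,D_I)$ we therefore get from (E3) that
\begin{eqnarray*}
m\circ(x\otimes\id)\circ\sigma
&=&\mu\circ(x\otimes\id)\circ(\id_P\otimes\ev_0)\circ\sigma\\
&=&\mu\circ(x\otimes\id)\circ(\id_P\otimes u)\\
&=&\mu\circ(\id\otimes u)\circ(x\otimes\id_{\K})\ =\ x\otimes\id_{\K}.
\end{eqnarray*}
The left-hand side is zero by Lemma \ref{null}, so $x=0$ by (E3). In the
same way, the composition
$$
P\otimes\K\otimes D_I\ \stackrel{\sigma\otimes\id}{\longrightarrow}\
P\otimes D_{[0,\delta]}\otimes D_I\ \cong\
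P\otimes D_I\otimes D_{[0,\delta]}\
\stackrel{\id\otimes m}{\longrightarrow}\ P\otimes D_I\otimes\K
$$
is both zero and the isomorphism which exchanges the last two factors. Hence
$P\otimes D_I\simeq 0$.

The number $\delta$ does not depend on the position of $I$. For $a<c<b$
there is an equivariant extension
$$
0\longrightarrow D_{(c,b]}\longrightarrow D_{(a,b]}\longrightarrow
D_{(a,c]}\longrightarrow 0,
$$
which stays exact after tensoring with $P$. Cutting an arbitrary interval
$(a,b]$ into finitely many pieces of length at most $\delta$ and applying
(E2), we obtain a).

\section{Proof of b) of Theorem \protect\ref{MAIN}}

Since $y_0$ is isolated and fixed by $H$, the $H$-algebra $D_I$ has the
direct summand $C_0(I,\K)$, on which $g\in H$ acts by
$\Ad\lambda_s(g,y_0)$. By (E4) it suffices to show that
\begin{equation}\label{goal}
K_0\bigl(C_0((-b,0],\K)\rtimes H\bigr)\neq 0
\end{equation}
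for small $b$, the crossed product being the full one.

For a compact interval $I$ let $C_I$ be the universal unital $C^*$-algebra
generated by a central copy of $C(I)$ and unitaries $w_g$, $g\in H$, with
$$
w_gw_h=e^{-is\omega_0(g,h)}w_{gh},
$$
where $s$ is the coordinate function on $I$. In particular
$C_{\{0\}}=C^*(H)$.

In a covariant representation $(\pi,U)$ of $C(I,\K)$ the unitaries
$\pi(\lambda_s(g,y_0))^*U_g$ commute with the range of $\pi$, and by
(\ref{proj}) they satisfy the relations of the $w_g$. Conversely, unitaries
with these two properties determine a covariant representation. This gives
the standard isomorphism
$$
C(I,\K)\rtimes H\cong C_I\otimes\K,
$$
cf. \cite{PR}, which is compatible with restriction to subintervals. The
full crossed product is exact. Hence the algebra in (\ref{goal}) is
$N_b\otimes\K$, where $N_b$ is the kernel of $C_{[-b,0]}\to C_{\{-b\}}$.

By property (T) there are a finite set $\Sigma\subseteq H$ and $\kappa>0$
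such that
\begin{equation}\label{T}
\sum_{g\in\Sigma}\|U_g\xi-\xi\|^2\geq\kappa\|\xi-\xi^H\|^2
\end{equation}
for every unitary representation $U$ of $H$ and every vector $\xi$. Here
$\xi^H$ is the orthogonal projection of $\xi$ onto the invariant vectors.
Put $\eta=\kappa/100$ and
$$
L=\sum_{g\in\Sigma}(1-w_g)^*(1-w_g)\in C_I .
$$

\begin{lemma}\label{gap}
For small $b>0$ the number $\eta$ is not in the spectrum of $L$ in
$C_{[-b,0]}$.
\end{lemma}

{\bf Proof.} By (\ref{T}) the spectrum of $L$ in $C_{\{0\}}$ is contained in
$\{0\}\cup[\kappa,\infty)$. Choose a continuous function $\varphi$ supported
in $(0,\kappa)$ with $\varphi(\eta)=1$. The algebra $C_{\{0\}}$ is the
inductive limit of the $C_{[-b,0]}$ as $b\to 0$, and $\varphi(L)=0$ in the
limit. So $\|\varphi(L)\|<1$ in $C_{[-b,0]}$ for small $b$.
\hfill $\Box$

\medskip

For such $b$ the spectral projection $p$ of $L$ for the interval $[0,\eta)$
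belongs to $C_{[-b,0]}$. The argument in the next lemma is that of
\cite{NPS}.

\begin{lemma}\label{ghost}
For small $b>0$ we have $p\in N_b$.
\end{lemma}

{\bf Proof.} Suppose that the image of $p$ in $C_{\{-b\}}$ is non-zero. Then
there is a representation of $C_{\{-b\}}$ with a unit vector $\xi$ such that
$\sum_{g\in\Sigma}\|w_g\xi-\xi\|^2\leq\eta$. Let $q$ be the projection onto
${\bf C}\xi$. The maps $\Ad w_g$ form a genuine unitary representation of
$H$ on the Hilbert--Schmidt operators, and
$$
\|w_gqw_g^*-q\|_2^2=2\bigl(1-|\langle w_g\xi,\xi\rangle|^2\bigr)
\leq 2\|w_g\xi-\xi\|^2 .
$$
By (\ref{T}) the invariant operator $q^H$, which is self-adjoint, satisfies
$\|q-q^H\|_2^2\leq 2\eta/\kappa<1/4$. By the min-max principle $q^H$ has
exactly one eigenvalue above $1/2$, and this eigenvalue is simple. The
corresponding line is invariant under all $w_g$. So there are scalars
$\chi(g)$ of modulus one with
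$$
\chi(g)\chi(h)=e^{ib\omega_0(g,h)}\chi(gh),
$$
that is, $e^{ib\omega_0}$ is a coboundary.

Now $H^2(H,{\bf R})=\Hom(H_2(H,{\bf Z}),{\bf R})$, so there is an integral
$2$-cycle $z$ with $\langle\omega_0,z\rangle\neq 0$. A coboundary is trivial
on $z$, whence $b\langle\omega_0,z\rangle\in 2\pi{\bf Z}$. This is impossible
when $0<b<2\pi/|\langle\omega_0,z\rangle|$.
\hfill $\Box$

\medskip

The character of $C_{[-b,0]}$ given by $s\mapsto 0$ and $w_g\mapsto 1$ sends
$L$ to $0$ and hence $p$ to $1$. Its restriction to $N_b$ shows that
$[p]\neq 0$ in $K_0(N_b)$. This proves (\ref{goal}), and with it b) of
Theorem \ref{MAIN}.
\hfill $\Box$

\medskip

Let ${\cal T}$ be the smallest class of $G$-algebras which contains the
compact ones, is closed under $\simeq$, suspensions, direct summands,
countable direct sums and sequential inductive limits, and contains the
third term of an equivariant extension whenever it contains the other two.

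\begin{cor}\label{C1}
Let $G$ be a countable group, and let $H\subseteq G$ be a subgroup with
property {\rm (T)} and with a real $2$-cocycle $\omega_0$ which is non-zero
in $H^2(H,{\bf R})$. Assume that $H$ has finite index or that $\omega_0$ is
bounded. Then there is a type I $G$-algebra $J\not\simeq 0$ such that
$E^G(P,J)=0$ for every compact $P$. In particular, $E^G$ is not compactly
generated. Moreover, ${\bf C}\notin{\cal T}$.
\end{cor}

{\bf Proof.} After subtracting a constant we may assume that $\omega_0$ is
normalized. Let $X=G/H$ and $y_0=H\in X$. Choose a section $\gamma:X\to G$
with $\gamma(y_0)=e$, and put $\alpha(g,x)=\gamma(gx)^{-1}g\gamma(x)\in H$.
Then $\alpha(gh,x)=\alpha(g,hx)\alpha(h,x)$, and so
$$
\omega(g,h,x)=\omega_0\bigl(\alpha(g,hx),\alpha(h,x)\bigr)
$$
satisfies (\ref{coc}) on $X$. For $g,h\in H$ we have
$\omega(g,h,y_0)=\omega_0(g,h)$.

Under either assumption every function $\omega(g,h,\cdot)$ is bounded. Let
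$Y$ be the spectrum of the unital $G$-invariant $C^*$-subalgebra of
$l_\infty(X)$ generated by these functions and $c_0(X)$. It is a compact
metrizable $G$-space in which $X$ is dense and consists of isolated points,
and $\omega$ extends to a cocycle on $Y$. By Theorem \ref{MAIN} the algebra
$J=D_{(-b,0]}$ has the stated properties for small $b$.

The class of all $A$ with $A\otimes J\simeq 0$ contains the compact objects
by a) of Theorem \ref{MAIN}. By (E2), (E3) and (E5) it has all the closure
properties of ${\cal T}$. It does not contain ${\bf C}$.
\hfill $\Box$

\medskip

We check the examples named in the introduction.

The universal cover of $Sp(4,{\bf R})$ defines a class on the Kazhdan group
$Sp(4,{\bf Z})$, and this class is bounded, \cite{BG}. It is non-zero over
${\bf R}$, because the preimage of $Sp(4,{\bf Z})$ in the cover has property
(T), \cite[Section 1.7]{BHV}, and so has no non-zero homomorphism to
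${\bf R}$. The corollary therefore applies to every countable group
containing $Sp(4,{\bf Z})$, such as $Sp(2n,{\bf Z})$ for $n\geq 2$ and
$SL(n,{\bf Z})$ for $n\geq 4$.

In $SL(3,{\bf Z})$ take for $H$ the principal congruence subgroup of level
$3$. It has property (T), cohomological dimension $3$ and Euler
characteristic $0$, and its third Betti number is $27$, \cite{LS}. Its second
Betti number is therefore $26$.

Finally, every class in $H^2(H,{\bf R})$ is bounded when $H$ is hyperbolic,
\cite{M}.

\section{Asymptotically split extensions close to a split one}

In this section there is no group action, tensor products are minimal, and
$\K$ denotes the compact operators on a separable Hilbert space. An extension
is {\it asymptotically split}, \cite{MT1}, if its quotient map has a family
of right inverses which form an asymptotic homomorphism. The Kadison--Kastler
distance of two $C^*$-algebras on one Hilbert space is the Hausdorff distance
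between their unit balls. Its complete version is the supremum of these
distances over all matrix amplifications. Let $F$ be the free group on two
generators and put $t_0=1/\sqrt 3$.

\begin{thm}\label{KK}
There are separable unital $C^*$-algebras $E_t$, $0\leq t\leq 3/4$, on one
separable Hilbert space, and extensions
$$
0\longrightarrow\K\longrightarrow E_t\longrightarrow C^*_r(F)
\longrightarrow 0
$$
with Busby invariants $\tau_t$, such that the following hold.

\medskip

a$)$ The path $\tau_t$ is continuous in the completely bounded norm, and the
path $E_t$ is continuous in the complete Kadison--Kastler metric.

\medskip

b$)$ All the extensions are asymptotically split, so all $E_t$ are
$E$-equivalent. For $t\leq t_0$ the extension splits and $E_t$ satisfies the
UCT.

\medskip

c$)$ For $t>t_0$ the algebra $E_t$ is not $KK$-equivalent to any exact
$C^*$-algebra. In particular, it does not satisfy the UCT and is not
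$KK$-equivalent to $E_{t_0}$.
\end{thm}

Let $\Delta\in{\bf C}F$ be the sum of the two generators and their inverses.
The spectrum of $\lambda(\Delta)$ is $[-2\sqrt3,2\sqrt3]$. A representation
is {\it tempered} if it is weakly contained in $\lambda$. By Fell absorption
the tensor product of a tempered representation with any other is tempered.

We use the unitary representations $\pi_t$, $0\leq t<1$, of $F$ on $l_2(F)$
constructed in \cite{PS}. They have the following properties.
\begin{enumerate}
\item[1)] $\pi_0=\lambda$, and $\pi_t(g)-\lambda(g)$ has finite rank.
\item[2)] $\delta_e$ is cyclic and
$\langle\pi_t(g)\delta_e,\delta_e\rangle=t^{|g|}$. Hence $\pi_t$ is tempered
for $t\leq t_0$, \cite{H}.
\item[3)] $d(s,t)=\sup_g\|\pi_s(g)-\pi_t(g)\|$ tends to $0$ as $s\to t$.
\end{enumerate}
The last property follows from Cauchy's estimate, because the $\pi_t$ belong
to an analytic family on the unit disc with $\sup_g\|\pi_z(g)\|$ locally
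bounded in $z$. We also need that
\begin{equation}\label{outlier}
\|\pi_t(\Delta)\|>2\sqrt3\qquad\mbox{for }t>t_0 .
\end{equation}
Indeed, the sum $\chi_n$ of all words of length $n$ is a polynomial in
$\Delta$. If (\ref{outlier}) failed, Haagerup's inequality, \cite{H}, would
give
$$
4\cdot3^{n-1}t^n\leq\|\pi_t(\chi_n)\|\leq\|\lambda(\chi_n)\|
\leq(n+1)(4\cdot3^{n-1})^{1/2}
$$
for all $n$, which is absurd.

Call a sequence $(\theta_n)$ of finite-dimensional unitary representations,
or more generally of unitary representations, {\it asymptotically tempered}
if $\limsup_n\|\theta_n(a)\|\leq\|\lambda(a)\|$ for all $a\in{\bf C}F$. Such
a sequence defines a $*$-homomorphism on $C^*_r(F)$ modulo null sequences.
As $*$-homomorphisms are completely contractive,
\begin{equation}\label{coeff}
\limsup_n\Bigl\|\sum_g\theta_n(g)\otimes y_g\Bigr\|\leq
\Bigl\|\sum_g\lambda(g)\otimes y_g\Bigr\|
\end{equation}
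for every finite family of finite rank operators $y_g$. In particular,
$(\theta_n\otimes\theta)$ is asymptotically tempered for every fixed
finite-dimensional representation $\theta$.

\begin{lemma}\label{close}
Let $(\theta_n)$ be asymptotically tempered. Then
$$
\limsup_n\|(\theta_n\otimes\pi_s)(a)-(\theta_n\otimes\pi_t)(a)\|
\leq 2d(s,t)\|\lambda(a)\|
$$
for every matrix $a$ over ${\bf C}F$. The sequence
$(\theta_n\otimes\pi_{s_n})$ is asymptotically tempered for any choice of
$s_n\in[0,3/4]$.
\end{lemma}

{\bf Proof.} The unitaries
$W_t(\delta_x\otimes\xi)=\delta_x\otimes\pi_t(x)\xi$ satisfy
$\lambda\otimes\pi_t=\Ad W_t\circ(\lambda\otimes1)$ and
$\|W_s-W_t\|=d(s,t)$. Hence
$$
\|(\lambda\otimes\pi_s)(a)-(\lambda\otimes\pi_t)(a)\|
\leq2d(s,t)\|\lambda(a)\|,
$$
and the first claim follows from 1) and (\ref{coeff}).

Since $\theta_n\otimes\pi_0$ is tempered and $d(0,t)\leq 2$, we get
$\limsup_n\|(\theta_n\otimes\pi_t)(a)\|\leq5\|\lambda(a)\|$. A
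$*$-homomorphism on ${\bf C}F$ which is bounded for the reduced norm is
contractive for it. This proves the second claim for constant $s_n$. The
general case follows from 3) by passing to convergent subsequences.
\hfill $\Box$

\medskip

For a representation $\sigma$ on ${\bf C}^k$ write
$\sigma\otimes\bar\sigma=1\oplus\sigma^0$, where $\sigma^0$ is the
conjugation action on matrices of trace zero. Send the generators of $F$ to
independent Haar unitaries of size $k$. By \cite{BC}, which extends
\cite{HT}, both $\sigma$ and $\sigma^0$ converge strongly to $\lambda$ as
$k\to\infty$, almost surely. We may therefore fix representations $\sigma_n$
on ${\bf C}^{k_n}$ such that $(\sigma_n)$, $(\bar\sigma_n)$ and
$(\sigma_n^0)$ are asymptotically tempered.

Apply Lemma \ref{close} to $\sigma_n\otimes\bar\sigma_m$ with one index
fixed. After passing to a subsequence we can then arrange that
\begin{equation}\label{off}
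\|(\sigma_n\otimes\bar\sigma_m\otimes\pi_t)(\Delta)\|\leq
2\sqrt3+\frac1{\max(n,m)}\qquad(n\neq m,\ 0\leq t\leq3/4).
\end{equation}
On $\bigoplus_n{\bf C}^{k_n}\otimes l_2(F)$ put
$$
u_t=\bigoplus_n\sigma_n\otimes\pi_t,\qquad E_t=C^*(u_t(F))+\K .
$$

{\bf Proof of Theorem \ref{KK}.} a) For a matrix $a$ over ${\bf C}F$ the
blocks of $u_s(a)-u_t(a)$ have finite rank. So its essential norm is at most
$2d(s,t)\|\lambda(a)\|$ by Lemma \ref{close}. Since $u_0$ is tempered, every
$u_t$ induces a unital $*$-homomorphism $\tau_t$ from $C^*_r(F)$ to the
Calkin algebra. It is injective because $C^*_r(F)$ is simple, and
$\|\tau_s-\tau_t\|_{cb}\leq2d(s,t)$.

A contraction $x\in M_k(E_s)$ has image $\tau_s(a)$ for a contraction
$a\in M_k(C^*_r(F))$. For every $\varepsilon>0$ there is a lift
$x'\in M_k(E_t)$ of $\tau_t(a)$ with $\|x-x'\|<2d(s,t)+\varepsilon$.
Rescaling $x'$ into the unit ball at most doubles the error. Thus the
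complete Kadison--Kastler distance between $E_s$ and $E_t$ is at most
$4d(s,t)$.

\medskip

b) Fix $t$, and for $r\geq1$ put
$$
v_r=\bigoplus_n\sigma_n\otimes\pi_{s(n,r)},\qquad
s(n,r)=t\min\bigl(1,\max(0,n-r)\bigr).
$$
Each $v_r(g)$ is a compact perturbation of $u_t(g)$ and depends continuously
on $r$. So the $v_r$ form a path of $*$-homomorphisms $C^*(F)\to E_t$ lifting
the quotient map $C^*(F)\to C^*_r(F)$. The blocks with $n\leq r$ are
tempered, and Lemma \ref{close} controls the others. Hence
$\limsup_{r\to\infty}\|v_r(a)\|\leq\|\lambda(a)\|$ for all $a\in C^*(F)$.
Composing the $v_r$ with any set-theoretic section $C^*_r(F)\to C^*(F)$ gives
an asymptotic splitting.

The Connes--Higson class of the extension is therefore zero, \cite{MT1}, and
$E_t$ is $E$-equivalent to $\K\oplus C^*_r(F)$. For $t\leq t_0$ the
representation $u_t$ is tempered, so the extension splits. Then $E_t$ is
$KK$-equivalent to $\K\oplus C^*_r(F)$, which satisfies the UCT, \cite{Cu}.

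\medskip

c) Let $\bar\sigma=\bigoplus_m\bar\sigma_m$, $N=\bigoplus_mM_{k_m}$ and
$B=C^*(\bar\sigma(F))+N$. Then $B/N$ is a quotient of $C^*_r(F)$. For a
separable $C^*$-algebra $A$ consider the sequence
\begin{equation}\label{seq}
K_0(A\otimes N)\longrightarrow K_0(A\otimes B)\longrightarrow
K_0(A\otimes(B/N)).
\end{equation}
It is exact when $A$ is exact. Its exactness depends only on the $KK$-class
of $A$, because the minimal tensor product is functorial on $KK$. It
therefore suffices to show that (\ref{seq}) is not exact for $A=E_t$,
$t>t_0$. This kind of obstruction comes from \cite{S,HLS}.

Let $T=(u_t\otimes\bar\sigma)(\Delta)\in E_t\otimes B$. It is block diagonal,
with blocks
$$
T_{n,m}\cong(\sigma_n\otimes\bar\sigma_m\otimes\pi_t)(\Delta),\qquad
T_{n,n}\cong\pi_t(\Delta)\oplus(\sigma_n^0\otimes\pi_t)(\Delta).
$$
By (\ref{outlier}) we can choose $\rho_1$ with
$2\sqrt3<\rho_1<\|\pi_t(\Delta)\|$. By 1) every block is a compact
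perturbation of an operator of norm $2\sqrt3$. So the spectrum of
$|T_{n,m}|$ in $[\rho_1,\infty)$ consists of finitely many eigenvalues of
finite multiplicity.

By (\ref{off}) and Lemma \ref{close}, all but finitely many of the operators
$T_{n,m}$, $n\neq m$, and $(\sigma_n^0\otimes\pi_t)(\Delta)$ have norm less
than $\rho_1$. Hence the spectrum of $|T|$ above $\rho_1$ is finite. Choose
$\rho\in(\rho_1,\|\pi_t(\Delta)\|)$ outside it, and let $p\in E_t\otimes B$
be the spectral projection of $|T|$ for $(\rho,\infty)$. Let $j\geq1$ be the
rank of the corresponding spectral projection of $|\pi_t(\Delta)|$.

The image of $T$ in $E_t\otimes(B/N)$ has norm at most
$\|(u_t\otimes\lambda)(\Delta)\|=2\sqrt3$, so the image of $p$ is zero.
Suppose that $[p]$ came from $K_0(E_t\otimes N)=\bigoplus_mK_0(E_t)$. Then the
$m$-th coordinate $p_m\in E_t\otimes M_{k_m}$ of $p$ would have class zero for
all large $m$. But for large $m$ the projection $p_m$ has rank $j$, so
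$[p_m]$ is the image of $j\in K_0(\K)$ in $K_0(E_t)$. By b) the index map of
the extension is zero, so $K_0(\K)\to K_0(E_t)$ is injective. This is a
contradiction.

Finally, an algebra satisfying the UCT is $KK$-equivalent to a commutative
one, and commutative algebras are exact. This completes the proof.
\hfill $\Box$

\end{document}
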